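# Dimension-free analytic regularity for eigenfunctions of Schrödinger operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an anisotropic analytic regularity result for the eigenfunctions of $N$-electron molecules, with a radius of analyticity independent of $N$ and with bounds of size $e^{CN}$. It applies to all neutral molecules with bounded nuclear charges and separated nuclei, whatever their shape, and no spectral gap is assumed. We deduce that the ground states are approximated in $H^1$, with error $e^{-L}$, by an explicit space of dimension $(2+L/N)^{O(N)}$. This is optimal, up to the constant in the exponent, among spaces that do not depend on the charges. We also compute the ground state energy to $L$ digits in time $(2+L/N)^{O(N)}$. In particular, an exponentially small error costs only $2^{O(N)}$, and an error $\varepsilon$ costs $C_\eta^N\varepsilon^{-\eta}$ for every $\eta>0$.

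**Contents**

1. Introduction
2. Electrostatic inequalities
3. Analytic regularity of eigenfunctions
4. Localization of ground states
5. Graded coverings of the configuration space
6. Approximation and computation of ground states

## 1. Introduction

We study how the regularity of the eigenfunctions of $H=-\Delta+V$, and the cost of approximating them, depend on the number $N$ of electrons. Here $x=(x_1,\dots,x_N)\in\mathbb R^{3N}$ and

$$
V(x)=\sum_{i<j}\frac1{|x_i-x_j|}-\sum_{j,k}\frac{Z_k}{|x_j-a_k|}+\sum_{k<l}\frac{Z_kZ_l}{|a_k-a_l|}.
$$

We fix $Z_*\ge2$ and $0<d_*\le 1$. The positions $a_1,\dots,a_M\in\mathbb R^3$ and the real charges $Z_k$ of the nuclei are always assumed to satisfy

$$
\sum_kZ_k=N,\qquad \tfrac12\le Z_k\le Z_*,\qquad |a_k-a_l|\ge d_*\quad(k\ne l).\tag{1.1}
$$

In particular, $M\le2N$. **All constants $C,c,\theta,s,\dots$ depend only on $Z_*$ and $d_*$.**

The operator $H$ acts on $\mathcal H=\bigwedge^NL^2(\mathbb R^3;\mathbb C^2)$, whose elements we regard as $\mathbb C^{2^N}$-valued functions. Its quadratic form $h$ has domain $\mathcal H^1=\mathcal H\cap H^1$. The number $E=\inf\operatorname{spec}H$ is an eigenvalue by Zhislin's theorem [26].

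The regularity theory near the singular set $S$ of $V$ goes back to Kato [12]. The analytic structure at two-particle collisions is described in [7]. Ammann, Carvalho and Nistor [2] blew up $S$ and proved that the eigenfunctions belong to Babuška–Kondratiev spaces of all orders. Fournais and Sørensen [8] found the optimal range of weights, and the blow-up method was extended in [3]. These results concern a fixed $N$. The motivation of [2] was numerical, and its authors named two further obstacles to optimal methods: the lack of anisotropic estimates, and the curse of dimensionality.

On the numerical side, weighted analyticity gives exponential convergence for problems in three variables, such as the Hartree–Fock equations [16, 17]. For $H$ itself, Yserentant's mixed regularity [25] gives a fixed algebraic rate that does not deteriorate with $N$. Recent algebraic error bounds can be found in [4, 9], and related results in Barron spaces in [5, 19]. Approximation to arbitrary algebraic order by Gaussians is studied in [23]. As stressed in [9], the constants and wave function norms in estimates of this kind may grow rapidly with $N$.

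We treat both obstacles together. Let $D(y)=\min_k|y-a_k|$. We introduce an extra index $0$ and put, for $1\le i,j\le N$,

$$
d_{ij}=|x_i-x_j|,\qquad d_{0j}=d_{j0}=\min\{1,D(x_j)\},\qquad \delta_j=\min_{0\le i\le N,\ i\ne j}d_{ij}.
$$

For $x\notin S$ and $w\in\mathbb C^{3N}$, with the convention $w_0=0$, let

$$
\|w\|_x=\max_{0\le i<j\le N}\frac{|w_i-w_j|}{d_{ij}}.
$$

This norm is anisotropic: a tight cluster may be translated by its distance to the other particles, however small its diameter. It is also of $\ell^\infty$ type, so all the electrons may move at once.

Our regularity result (Theorem 3.4) says that a normalized eigenfunction $\psi$ with eigenvalue $O(N)$ extends holomorphically and satisfies

$$
|\psi(x+w)|\le \frac{e^{CN}}{\sqrt{N!}}\prod_{j}\delta_j(x)^{-3/2}\qquad\text{for }\|w\|_x<\theta.\tag{1.2}
$$

The same holds for wave packets of energy $O(N)$.

Our main results (Theorems 6.1 and 6.2) are consequences of (1.2). For $L\ge1$ we construct a space $X_L\subset\mathcal H^1$ such that every normalized ground state satisfies

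$$
\operatorname{dist}_{H^1}(\psi,X_L)\le e^{-L},\qquad \dim X_L\le C^N(1+L/N)^{94N}.\tag{1.3}
$$

For rational data of bit length $b$, a deterministic algorithm computes $E$ with error $e^{-L}$ in

$$
(2+L/N)^{CN}\,b^{C}\tag{1.4}
$$

bit operations. Since $(2+L/N)^{CN}\le C_\eta^Ne^{\eta L}$, every algebraic order of convergence is attained with a constant that is singly exponential in $N$. Within the bound (1.4), $N$ digits cost $2^{O(N)}$, as does the first digit.

Theorem 6.3 shows that the order $N\log(2+L/N)$ of $\log\dim X_L$ cannot be improved in any regime of $N$ and $L$, for spaces independent of the charges. We prove no lower bound for general algorithms. Without the restrictions (1.1), the energy problem is QMA-hard according to the preprint [21]. The exponent $94$ is not optimized, and the algorithm is not meant to be practical.

The proof of (1.2) uses complex deformations that preserve the collisions. This idea is due to Hunziker [10] and was applied to regularity by Jecko [11]. It is related to the cluster derivatives of [6]. To obtain a radius independent of $N$, we use Lipschitz vector fields on $\mathbb R^3$ and smooth them, for each electron, at the scale of its nearest neighbor. The Jacobian is then controlled by an inequality of Lieb and Yau [15], and the potential by a complex version of Onsager's inequality [20].

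To pass from (1.2) to (1.3), we need decay estimates that are uniform in $N$. A uniform lower bound on the ionization energy is given for neutral atoms in [22], but we know of none for arbitrarily large molecules. We prove a substitute in Proposition 4.3.

The paper is organized as follows. Section 2 contains the electrostatic estimates, and Section 3 the proof of (1.2). In Section 4 we show that ground states carry little mass near $S$ and far from the nuclei. Section 5 covers the remaining region by anisotropic cells and counts them modulo permutations. Section 6 combines these results.

## 2. Electrostatic inequalities

### 2.1. Hardy inequalities

Hardy's inequality, applied near each of the separated nuclei, gives

$$
\int_{\mathbb R^3}\min\{1,D\}^{-2}|u|^2\le C\|u\|_{H^1(\mathbb R^3)}^2.\tag{2.1}
$$

Lieb and Yau [15, Theorem 5] proved that $\sum_j\int(\min_{i\ne j}|x_i-x_j|)^{-2}|u|^2\le C\|\nabla u\|^2$ for $u\in\mathcal H^1$, with a universal constant. Together these give

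$$
\int\sum_j\delta_j^{-2}|u|^2\le C\big(\|\nabla u\|^2+N\|u\|^2\big),\qquad u\in\mathcal H^1.\tag{2.2}
$$

### 2.2. Stability under complex displacements

For $\|w\|_x\le\frac1{10}$ we define $V(x+w)$ by replacing each distance $|\xi|$ with the principal branch of $\sqrt{\xi\cdot\xi}$. The dot product is bilinear. Let $V_1(x)$ be the sum of $1/d_{ij}$ over the pairs of electrons with $d_{ij}\le1$.

**Proposition 2.1.** *There is $\theta_0\in(0,\frac1{10}]$ such that, for $x\notin S$ and $\|w\|_x\le\theta_0$,*

$$
\operatorname{Re}V(x+w)\ge cV_1(x)-C\sum_j d_{0j}^{-1}.
$$

*Proof.* Divide $\mathbb R^3$ into cubes $Q$ of side $\frac12$, and let $m_Q$ be the number of electrons in $Q$. Using $2m_Qm_{Q'}\le m_Q^2+m_{Q'}^2$, we get

$$
\sum_{i,j=1}^Ne^{-|x_i-x_j|^2/2}\le C\sum_Qm_Q^2\le C(V_1+N).\tag{2.3}
$$

We split $(\xi\cdot\xi)^{-1/2}=\frac2{\sqrt\pi}\int_0^\infty e^{-t^2\xi\cdot\xi}dt$ at $t=1$.

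Consider first the part $t>1$. For a pair at real distance $r$, we have $|\xi\cdot\xi-r^2|\le3\theta_0r^2$. The real value of this part is positive, at most $Cr^{-1}e^{-r^2/2}$, and at least $c/r$ if $r\le1$. The displacement changes it by at most $C\theta_0r^{-1}e^{-r^2/2}$. By (2.3), the electron pairs contribute at least $cV_1-C\theta_0(V_1+N)$ to the real part. The pairs of nuclei contribute a positive amount. The mixed pairs contribute at least $-C\sum_jd_{0j}^{-1}$, because the nuclei are separated.

The part $t<1$ equals $\int e^{ik\cdot\xi}\,m(dk)$, where $m(dk)=(2\pi^2|k|^2)^{-1}e^{-|k|^2/4}dk$. Its total contribution is $\frac12\int\varrho(k)\varrho(-k)\,m(dk)-O(N)$, where $\varrho=\varrho_0-\sigma$ and

$$
\varrho_0(k)=\sum_lZ_le^{ik\cdot a_l}-\sum_je^{ik\cdot x_j},\qquad
\sigma(k)=\sum_{\beta\in\mathbb N_0^3\setminus\{0\}}\frac{(ik)^\beta}{\beta!}\sum_jw_j^\beta e^{ik\cdot x_j}.
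$$

Since $\varrho_0(-k)=\overline{\varrho_0(k)}$, the real part of the integral is at least

$$
\|\varrho_0\|^2-2\|\varrho_0\|\|\sigma\|-\|\sigma\|^2\ge-2\|\sigma\|^2,
$$

with norms in $L^2(m)$. We have $|w_j|\le\theta_0$ and $|k|^{2l-2}e^{-|k|^2/8}\le8^ll!$ for $l\ge1$. The Fourier transform of $e^{-|k|^2/8}$ is a multiple of $e^{-2|y|^2}$. Hence (2.3) gives

$$
\|\sigma\|\le C\sum_{l\ge1}\frac{3^l}{l!}(8^ll!)^{1/2}\theta_0^l\,(V_1+N)^{1/2}\le C\theta_0(V_1+N)^{1/2}.
$$

We now take $\theta_0$ small and use $N\le\sum_jd_{0j}^{-1}$. ∎

By (2.1), it follows that $h(u)\ge\frac12\|\nabla u\|^2-CN\|u\|^2$. We also have $E\le CN$. Indeed, by Lieb's variational principle [13], $E$ is at most the Hartree–Fock energy of any one-particle operator $0\le\gamma\le1$ of trace $N$. Take $\gamma=\sum\gamma_k$, where $\gamma_k$ is $Z_k/\lceil Z_*\rceil$ times the projection onto $\lceil Z_*\rceil$ fixed radial orbitals in $B(a_k,d_*/2)$. These neutral atoms do not interact, by Newton's theorem. Thus $|E|\le CN$.

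### 2.3. The field energy

Let $\mathcal D(\mu,\mu')=\iint|y-y'|^{-1}d\mu\,d\mu'$ and $\mathcal D(\mu)=\mathcal D(\mu,\mu)$. Given $x\notin S$, smear the $j$-th electron uniformly over $B(x_j,\delta_j/100)$ and the $k$-th nucleus over $B(a_k,d_*/4)$. Let $\mathbf E$ be the gradient of the potential of all the smeared charges.

**Lemma 2.2.** *(i) We have $\int_{\mathbb R^3}|\mathbf E|^2\le C\big(V+C\sum_jd_{0j}^{-1}\big)$.*

*(ii) Let $D(y)\ge2r+1$. Let $\mu\ge0$ be the smeared measure of $m$ of the electrons, and assume that it is supported in $B(y,\frac43r)$. Then*

$$
m^2/r\le C\mathcal D(\mu)\le C\int_{B(y,2r)}|\mathbf E|^2.
$$

*Proof.* (i) The quantity $\frac1{8\pi}\int|\mathbf E|^2$ is the Coulomb energy of the smeared charges, including self-energies of total size at most $C\sum\delta_j^{-1}$. By Newton's theorem, smearing affects only electron–nucleus pairs at distance less than $1$, and by at most $C\sum d_{0j}^{-1}$ in total. Now use $\sum\delta_j^{-1}\le2V_1+\sum d_{0j}^{-1}$ and Proposition 2.1.

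(ii) The first inequality is clear. Let $\mu_e$ be the smeared measure of all the electrons, so that $\operatorname{div}\mathbf E=4\pi\mu_e$ in $B(y,2r)$. Let $\chi\ge0$ be a standard cutoff in that ball, equal to $1$ on $B(y,\frac43r)$. By Sobolev's inequality,

$$
\Big|\int\varphi\chi\,d\mu_e\Big|\le\|\mathbf E\|_{L^2(B(y,2r))}\|\nabla(\chi\varphi)\|\le C\|\mathbf E\|_{L^2(B(y,2r))}\|\nabla\varphi\|.
$$

By duality this bounds $\mathcal D(\chi\mu_e)$, which is at least $\mathcal D(\mu)$. ∎

## 3. Analytic regularity of eigenfunctions

### 3.1. A smoothed distance function

Let $y$ run over the positions of all the electrons and nuclei other than the $j$-th electron, and define

$$
\rho_j(x)=\Big(1+\sum_y|x_j-y|^{-6}\Big)^{-1/6}\le\delta_j(x).
$$

This function is continuous on $\mathbb R^{3N}$ and smooth off $S$. Put $m_{jk}=(\rho_j/d_{jk})^7$ for distinct electrons $j,k$, and $m_{jj}=1$. We write $\nabla_k$ for the gradient in $x_k$.

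**Lemma 3.1.** *Off $S$, the following hold.*

1. *$|\nabla_k\rho_j|\le m_{jk}$ and $|\nabla_k\nabla\rho_j|\le Cm_{jk}/\rho_j$.*
2. *The row and column sums of $(m_{jk})$, and hence its norm on $\ell^2$, are at most $C$.*
3. *$\sum_j\rho_j^{-2}\le C\sum_j\delta_j^{-2}$.*

*Proof.* Let $U=\rho_j^{-6}$. Then

$$
\nabla\rho_j=-\tfrac16\rho_j^7\nabla U,\qquad \nabla_k\nabla\rho_j=7\rho_j^{-1}\nabla_k\rho_j\otimes\nabla\rho_j-\tfrac16\rho_j^7\nabla_k\nabla U.
$$

Since $\sum_y(\rho_j/|x_j-y|)^6\le1$, the row sums are at most $2$, and (1) follows.

Fix $k$ and order the other electrons by their distance to $x_k$. If $j$ is the $l$-th one, then at least $l$ other electrons lie within $2d_{jk}$ of $x_j$. Hence $m_{jk}\le(64/l)^{7/6}$, which is summable in $l$. This proves (2).

For (3), we have $\rho_j^{-2}=\rho_j^4U\le C\delta_j^{-2}+\sum_{k\ne j}\delta_j^3d_{jk}^{-5}$, where $k$ runs over the electrons. The balls $B(x_j,\delta_j/2)$ are disjoint. Therefore, for fixed $k$,

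$$
\sum_{j\ne k}\delta_j^3d_{jk}^{-5}\le C\int_{|y-x_k|\ge\delta_k/2}|y-x_k|^{-5}dy\le C\delta_k^{-2}.\qquad∎
$$

### 3.2. Lifting vector fields to the configuration space

Let $\mathcal L$ be the Banach space of bounded Lipschitz maps $f:\mathbb R^3\to\mathbb C^3$ that vanish at the nuclei, with norm $\|f\|=\max\{\sup|f|,\operatorname{Lip}f\}$. Fix a smooth probability density $\phi$ supported in $B(0,\frac18)$. The *lift* of $f$ is the vector field $v=(v_1,\dots,v_N)$ given by

$$
v_j(x)=\int f\big(x_j+\rho_j(x)z\big)\phi(z)\,dz.
$$

It is continuous, linear in $f$, and commutes with permutations. Since $|v_j-f(x_j)|\le\|f\|\delta_j/8$, we have

$$
\|v(x)\|_x\le2\|f\|.\tag{3.1}
$$

The function $(y,t)\mapsto\int f(y+tz)\phi(z)dz$ has first derivatives bounded by $C\|f\|$ and second derivatives bounded by $C\|f\|/t$. Lemma 3.1 then gives

$$
\|v'(x)\|_{\ell^2\to\ell^2}\le C\|f\|,\qquad|\nabla_k\nabla v_j|\le C\|f\|m_{jk}/\rho_j,\tag{3.2}
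$$

where $v'$ is the Jacobian matrix. For small $\|f\|$ define

$$
G=\big((1+v')^{-1}\big)^T,\qquad g_k=\tfrac12\operatorname{tr}\big[(1+v')^{-1}\nabla_kv'\big].
$$

The trace norm of a matrix is at most the sum of the Euclidean norms of its rows. Hence $|g_k|\le C\|f\|\sum_jm_{jk}/\rho_j$, and Lemma 3.1 yields

$$
|g|^2\le C\|f\|^2\sum_j\delta_j^{-2}.\tag{3.3}
$$

We define a sesquilinear form on $\mathcal H^1$ by

$$
h_f(u_1,u_2)=\int\big[G(\nabla-g)\bar u_1\big]\cdot\big[G(\nabla-g)u_2\big]+V(x+v(x))\,\bar u_1\cdot u_2 .
$$

If $f$ is real and small, then $x\mapsto x+v(x)$ is a bi-Lipschitz homeomorphism by (3.2). It maps $S$ into $S$, and by (3.1) it maps the complement of $S$ into itself. We obtain a unitary operator on $\mathcal H$,

$$
U_f\psi=\det(1+v')^{1/2}\,\psi\circ(\mathrm{id}+v).
$$

**Lemma 3.2.** *There are $\theta_1,C_0>0$ such that $h_f$ is a holomorphic family of bounded forms on $\mathcal H^1$ for $\|f\|<\theta_1$, and*

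$$
\operatorname{Re}h_f(u,u)+C_0N\|u\|^2\ge\tfrac12\|\nabla u\|^2+N\|u\|^2.\tag{3.4}
$$

*For real $f$, the associated operator is $H_f=U_fHU_f^{-1}$.*

*Proof.* By (3.2), (3.3) and (2.2), the kinetic part of $h_f(u,u)$ differs from $\|\nabla u\|^2$ by at most $C\|f\|(\|\nabla u\|^2+N\|u\|^2)$. By (3.1), Proposition 2.1 and (2.1), the real part of the potential term is at least $-\frac14\|\nabla u\|^2-CN\|u\|^2$. This gives (3.4). Boundedness and holomorphy follow from (2.2) and dominated convergence.

For real $f$, we have $g=\frac12\nabla\log\det(1+v')$. A change of variables gives $h_f(U_f\psi,U_f\psi)=h(\psi)$ for antisymmetric $\psi\in C_c^\infty(\mathbb R^{3N}\setminus S)$. These functions are dense in $\mathcal H^1$, because $S$ has codimension three, and $U_f$ maps them onto themselves. The last assertion follows. ∎

### 3.3. Holomorphic extension

For $\Lambda\ge0$, let $\Pi$ be the spectral projection of $H$ for $(-\infty,\Lambda N]$.

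**Theorem 3.3.** *The map $f\mapsto U_f\Pi$ extends holomorphically from real $f$ to the ball $\|f\|<\theta_1$ of $\mathcal L$, and*

$$
\|U_f\Pi\|\le\exp\big(C(1+\Lambda)N\|f\|\big).
$$

*Proof.* For $0\le t\le1$, let $G_t,g_t$ correspond to $tf$, and put

$$
A_t=v\cdot G_t(\nabla-g_t)+\tfrac12\operatorname{tr}\big[(1+tv')^{-1}v'\big],\qquad\mathcal R_t=(H_{tf}+C_0N)^{-1}.
$$

As $|v|\le\sqrt N\|f\|$, we have $\|A_tu\|\le C\|f\|(\sqrt N\|\nabla u\|+N\|u\|)$ on $\mathcal H^1$. By (3.4), $\|\mathcal R_t\|\le1/N$ and $\|\nabla\mathcal R_t\|\le\sqrt{2/N}$. Thus $B_t=A_t\mathcal R_t$ is a bounded operator on $\mathcal H$, holomorphic in $f$, with $\|B_t\|\le C\|f\|$.

Let $f$ be real. By the chain rule and density, $\partial_tU_{tf}\psi=A_tU_{tf}\psi$ for $\psi\in\mathcal H^1$, in integrated form. Put $K=(H+C_0N)\Pi$, so that $\|K\|\le(\Lambda+C_0)N$. Lemma 3.2 shows that $X_t=U_{tf}\Pi$ satisfies $X_t=\mathcal R_tX_tK$. Hence $\partial_tX_t=B_tX_tK$, and

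$$
U_f\Pi=\sum_{l\ge0}\int_{1>t_1>\dots>t_l>0}B_{t_1}\cdots B_{t_l}\,\Pi K^l\,dt.
$$

The right-hand side makes sense for complex $f$, is holomorphic, and has the stated bound. ∎

**Theorem 3.4.** *There is $\theta\in(0,\theta_0]$ with the following property. Let $\psi=\Pi\psi$ be normalized and let $x\notin S$. Then $w\mapsto\psi(x+w)$ extends holomorphically to $\{\|w\|_x<\theta\}$, where*

$$
|\psi(x+w)|\le e^{C(1+\Lambda)N}(N!)^{-1/2}\prod_j\delta_j(x)^{-3/2}.
$$

*Proof.* Write $\delta_j=\delta_j(x)$. Consider the function equal to $w_j$ on $\overline B(x_j,\delta_j/4)$ and to $0$ at the nuclei. Its supremum and Lipschitz constant are at most $2\|w\|_x$. Whitney's extension operator for bounded Lipschitz functions is linear, with norm bounded independently of the closed set [24, Chapter VI, §2]. It gives $f_w\in\mathcal L$, linear in $w$, with $\|f_w\|\le C\|w\|_x$.

Let $\Omega$ be the product of the cubes with centers $x_j$ and half-sides $\delta_j/32$. On $\Omega$ we have $\rho_j\le\frac98\delta_j$, so the lift of $f_w$ equals $w$ there. Therefore $u(w)=(U_{f_w}\psi)|_\Omega$ equals $\psi(\cdot+w)$ for real $w$. By Theorem 3.3, it is holomorphic for $\|w\|_x<2\theta$ if $\theta$ is small. The $N!$ permuted copies of $\Omega$ are disjoint and $U_{f_w}\psi$ is antisymmetric, so

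$$
\|u(w)\|_{L^2(\Omega)}\le e^{C(1+\Lambda)N}(N!)^{-1/2}.
$$

The distributional derivative $\partial^\beta u(w)$ on $\Omega$ equals $\partial_w^\beta u(w)$, since this holds for real $w$. Let $\|w\|_x<\theta$ and $\beta\in\{0,1\}^{3N}$. Cauchy's estimate on the polydisc with radii $c\delta_j$ bounds $\prod_j\delta_j^{|\beta_j|}\|\partial^\beta u(w)\|_{L^2(\Omega)}$ by $C^N$ times the last expression. The one-dimensional Sobolev inequality, applied in each variable, gives

$$
\sup_\Omega|u|^2\le C^N|\Omega|^{-1}\sum_{\beta\in\{0,1\}^{3N}}\prod_j\delta_j^{2|\beta_j|}\,\|\partial^\beta u\|_{L^2(\Omega)}^2.
$$

So $u(w)$ is holomorphic with values in $C(\overline\Omega)$. Its value at the center $x$ is the required extension. ∎

## 4. Localization of ground states

### 4.1. Overview

The goal of this section is an exponential moment bound for the weight

$$
W=W_1+W_2,\qquad W_1=\sum_j\log\frac1{\delta_j},\qquad W_2=\sum_jD(x_j)^{1/30}.
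$$

The difficult part is $W_2$. We must show that a state with many distant electrons has an energy well above $E$. To do so, we freeze these electrons, move them as classical charges to better positions, and then turn them back into fermions.

Let $Y$ be a set of $k$ points on which $D\ge1$. Let $u$ be a normalized, antisymmetric, compactly supported $H^1$ function of the other $N-k$ electrons, with one-particle density $\varrho_u$. Put

$$
\mathcal E(u,Y)=\|\nabla u\|^2+\int V(x',Y)|u(x')|^2dx',\qquad\mathcal E^+=\mathcal E+C_1N.
$$

By Lemma 2.2(i) and (2.1), we can fix $C_1$ so that

$$
N+\|\nabla u\|^2+\int\|\mathbf E\|_{L^2(\mathbb R^3)}^2|u(x')|^2dx'\le C\mathcal E^+(u,Y),\tag{4.1}
$$

where $\mathbf E$ is the field of the configuration $(x',Y)$.

### 4.2. Inserting electrons

We make room for each new electron by blowing up a random point to a small ball.

**Lemma 4.1.** *Let $r\ge2$ and $0<\epsilon\le\frac1{16}$, and assume $D\ge r$ on $Y$. Put $s_y=\min\{r,\operatorname{dist}(y,Y\setminus\{y\})\}$. Then*

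$$
E\le\mathcal E(u,Y)+C\epsilon^3\mathcal E^+(u,Y)+C\epsilon^{-2}\sum_{y\in Y}s_y^{-2}.
$$

*Proof.* Put $B_y=B(y,s_y/4)$ and $\ell_y=\epsilon s_y$. Choose $z_y$ uniformly in $B(y,s_y/16)$, independently for different $y$. A given point lies in $B(z_y,\ell_y)$ with probability at most $(16\epsilon)^3$.

Let $T$ be the identity outside the balls $B(z_y,\ell_y)$. Inside such a ball, let $T$ be the radial map about $z_y$ given by

$$
t\mapsto t+(\ell_y-t)^2/(4\ell_y).
$$

Its range omits $B(z_y,\ell_y/4)$, and its inverse is $2$-Lipschitz. Its Jacobian $J$ is continuous away from the centers and satisfies $|\nabla\log J|\le C/|\cdot-z_y|$ in the ball. Define an isometry $\iota$ of $L^2(\mathbb R^3)$ by $(\iota\varphi)\circ T=J^{-1/2}\varphi$, with $\iota\varphi=0$ on the omitted balls. Then

$$
\|\nabla\iota\varphi\|^2\le\|\nabla\varphi\|^2+C\sum_y\int_{B(z_y,\ell_y)}\Big(|\nabla\varphi|^2+\frac{|\varphi|^2}{|\cdot-z_y|^2}\Big).
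$$

This holds for smooth $\varphi$ vanishing near the centers, and hence on $H^1$.

Our trial state is the exterior product of $\iota^{\otimes(N-k)}u$ with one rescaled radial orbital in each omitted ball. The supports are disjoint, so there are no exchange terms. By Newton's theorem, the new orbitals act as point charges at the $z_y$.

*Kinetic energy.* Its expected increase is at most

$$
C\epsilon^3\|\nabla u\|^2+C\sum_y\Big(\epsilon s_y^{-2}\int_{B_y}\varrho_u+\epsilon^{-2}s_y^{-2}\Big).
$$

Hölder's and Young's inequalities give $\epsilon s_y^{-2}\int_{B_y}\varrho_u\le\epsilon^3\int_{B_y}\varrho_u^{5/3}+C\epsilon^{-2}s_y^{-2}$. The Lieb–Thirring inequality $\int\varrho_u^{5/3}\le C\|\nabla u\|^2$ [14] then gives a bound of the required form.

*Potential energy.* Fix $x'$ and put $F_y=\int_{B(y,s_y/2)}|\mathbf E|^2$. These balls are disjoint. By (4.1), it suffices to bound the expected increase of $V$ by $C\epsilon^3\sum F_y$.

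Let $n_y$ be the number of electrons of $(x',Y)$ in $B_y$, and let $\mu_y$ be their smeared measure. By Lemma 2.2(ii),

$$
n_y^2/s_y+\mathcal D(\mu_y)\le CF_y.\tag{4.2}
$$

Consider first the pairs inside one ball $B_y$. The repulsion between two old electrons changes with probability at most $C\epsilon^3$, and then it at most doubles. The total cost is at most $C\epsilon^3\mathcal D(\mu_y)$. The expected repulsion between an old electron and the new one does not increase, because $|Tx_j-z_y|\ge|x_j-z_y|$ and $1/|\cdot|$ is superharmonic.

For the other pairs, let $\sigma_y$ be the expected change of the counting measure of the electrons in $B_y$. It has mass zero and is supported in $\overline B(y,s_y/8)$. Let $\Phi_y$ be the potential of the original point charges outside $B_y$. By independence, these pairs contribute exactly

$$
-\sum_y\int\Phi_y\,d\sigma_y+\frac12\sum_{y\ne y'}\mathcal D(\sigma_y,\sigma_{y'}).\tag{4.3}
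$$

Let $\varphi$ be harmonic in $B_y'=B(y,s_y/5)$. The mean of $\varphi(z_y)$ is $\varphi(y)$. Hence, by (4.2) and interior estimates,

$$
\Big|\int\varphi\,d\sigma_y\Big|\le Cn_y\epsilon^3\ell_y\sup_{B(y,s_y/8)}|\nabla\varphi|\le C\epsilon^4F_y^{1/2}\|\nabla\varphi\|_{L^2(B_y')}.
$$

So there is a vector field $p_y$ supported in $B_y'$, with $\|p_y\|_{L^2}\le C\epsilon^4F_y^{1/2}$, such that $\int\varphi\,d\sigma_y=\int p_y\cdot\nabla\varphi$ for all harmonic $\varphi\in H^1(B'_y)$.

An electron at distance $t$ from $y$ is smeared over a radius at most $t/100$. Thus the charges outside $B_y$ remain outside $B_y'$ after smearing. On $B_y'$, the fields $\nabla\Phi_y$ and $\mathbf E$ therefore differ only by the field of $\mu_y$, and $\|\nabla\Phi_y\|^2_{L^2(B'_y)}\le CF_y$. The first term in (4.3) is then at most $C\epsilon^4\sum F_y$. For the second,

$$
\sum_{y\ne y'}\mathcal D(\sigma_y,\sigma_{y'})=\sum_{y\ne y'}\mathcal D(\operatorname{div}p_y,\operatorname{div}p_{y'})\le\mathcal D\Big(\operatorname{div}\sum_yp_y\Big)\le4\pi\sum_y\|p_y\|^2 .
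$$

This completes the proof. ∎

### 4.3. Moving distant electrons

Let $t\ge2r$. We call a point of $Y$ *isolated* if its distance to the nuclei and to the rest of $Y$ exceeds $3t$. Let $\mathcal O$ be the set of points at distance more than $r$ from the nuclei and from $Y$.

**Lemma 4.2.** *There is $C_2$ with the following property. If more than $C_2Nr/t$ points are isolated, then one of them can be moved into $\mathcal O$ so that $\mathcal E(u,Y)$ decreases by at least $1/t$.*

*Proof.* Let

$$
\Phi=|\cdot|^{-1}*\Big(\sum_kZ_k\delta_{a_k}-\varrho_u-\sum_{y\in Y}\delta_y\Big),\qquad m=\sup_{\mathcal O}\Phi,\qquad\Phi^y=\Phi+|\cdot-y|^{-1}.
$$

Moving $y$ to $z$ lowers the energy by $\Phi^y(z)-\Phi^y(y)$. Assume that no move gains $1/t$. Since $\Phi^y\ge\Phi$, every isolated $y$ then satisfies $\Phi^y(y)\ge m-1/t$.

Replace each isolated point $y$ by the uniform probability measure $\beta_y$ on the sphere $\partial B(y,t)$, and call the resulting potential $\tilde\Phi$. It equals $\Phi$ outside these spheres and is subharmonic inside them. Let $\mathcal Z$ consist of the nuclei and the non-isolated points. By the maximum principle,

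$$
\Psi:=m+1/t-\tilde\Phi\ge1/t\quad\text{on }\{\operatorname{dist}(\cdot,\mathcal Z)>r\}.
$$

On this set $-\Delta\Psi\ge4\pi\sum\beta_y$. Since $\Phi^y$ is subharmonic in $B(y,3t)$, we have $\int\tilde\Phi\,d\beta_y\ge\Phi^y(y)-1/t$. Hence $\int\Psi\,d\beta_y\le3/t$.

We now use the classical Allegretto–Piepenbrink test function $\varphi^2/\Psi$, with $\varphi=\min\{1,(\operatorname{dist}(\cdot,\mathcal Z)/r-1)_+\}$. The total charge is zero and has compact support, so $\nabla\Psi(z)=O(|z|^{-3})$ and there is no boundary term at infinity. Thus

$$
4\pi\sum_y\int\frac{d\beta_y}\Psi\le\int\nabla\frac{\varphi^2}\Psi\cdot\nabla\Psi\le\int|\nabla\varphi|^2\le CNr.
$$

By Jensen's inequality, each integral on the left is at least $t/3$. So there are at most $CNr/t$ isolated points. ∎

Let $\mathcal N_R(x)$ be the number of electrons with $D(x_j)\ge R$.

**Proposition 4.3.** *There is $R_0$ such that, for $R\ge R_0$,*

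$$
H\ge E+cR^{-11/20}\mathcal N_R-CNR^{-3/5}.
$$

*Proof.* Take $r=R^{1/2}$, $t=R^{11/20}$ and $\epsilon=R^{-1/5}$. We claim that, if $D\ge R/2$ on $Y$, then

$$
\mathcal E(u,Y)\ge E+\frac k{28t}-CNR^{-3/5}.\tag{4.4}
$$

We may assume $\mathcal E\le E+N$, and then $\mathcal E^+\le CN$.

Displace the points of $Y$ independently and uniformly within distance $R/8$, obtaining a set $Y_1$. By Newton's theorem, $\mathbb E\,\mathcal E(u,Y_1)\le\mathcal E(u,Y)$. Let $\varrho$ be the mean density of $Y_1$. Lemma 2.2(ii), applied to $(x',Y)$, gives $\varrho(z)^2\le CR^{-5}\int_{B(z,R/4)}|\mathbf E|^2$. Hence $\int\varrho^2\le CNR^{-2}$ by (4.1). Let $\Sigma$ be the sum of $|y-y'|^{-2}$ over the ordered pairs in $Y_1$ at distance at most $3t$. By Young's inequality,

$$
\mathbb E\,\Sigma\le Ct\int\varrho^2\le CNtR^{-2}.
$$

At least $k-9t^2\Sigma$ points of $Y_1$ are isolated. A move as in Lemma 4.2 lowers their number by at most $28$, since a ball of radius $3t$ contains at most $27$ of them. Repeated moves therefore lead to a set $Y_2$ with

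$$
\mathcal E(u,Y_2)\le\mathcal E(u,Y_1)-\frac1{28t}\big(k-9t^2\Sigma-C_2Nr/t\big)_+.
$$

We have $D\ge r$ on $Y_2$. Two points of $Y_2$ at distance less than $r$ have not been moved, so $\sum_{Y_2}s_y^{-2}\le Nr^{-2}+\Sigma$. We apply Lemma 4.1 to $Y_2$ and take expectations:

$$
E\le\mathcal E(u,Y)-\frac k{28t}+CN\Big(\frac r{t^2}+\epsilon^3+\frac1{\epsilon^2r^2}+\frac{(t+\epsilon^{-2})t}{R^2}\Big).
$$

This is (4.4).

Now choose $\chi_0^2+\chi_1^2=1$ on $\mathbb R^3$, with $\chi_1=0$ where $D\le R/2$, $\chi_1=1$ where $D\ge R$, and $|\nabla\chi_i|\le C/R$. For $\psi\in\mathcal H^1$ and $I\subset\{1,\dots,N\}$, put $\psi_I=\prod_{j\in I}\chi_1(x_j)\prod_{j\notin I}\chi_0(x_j)\psi$. The IMS formula gives

$$
h(\psi)\ge\sum_Ih(\psi_I)-CNR^{-2}\|\psi\|^2.
$$

In $h(\psi_I)$, drop the kinetic energy of the electrons in $I$, freeze their positions and spins, and apply (4.4). Since $\sum_I|I|\,\|\psi_I\|^2\ge\int\mathcal N_R|\psi|^2$, the proposition follows. ∎

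### 4.4. Weighted estimates

Two electrons having the same electron as nearest neighbor subtend an angle of at least $\pi/3$ at it, so there are at most twelve such electrons. It follows that, almost everywhere,

$$
|\nabla W_1|^2+|\nabla W|^2\le C\sum_j\delta_j^{-2}.\tag{4.5}
$$

**Theorem 4.4.** *There is $s>0$ such that every normalized ground state satisfies*

$$
\int e^{2sW}\Big(|\nabla\psi|^2+\sum_j\delta_j^{-2}|\psi|^2\Big)\le e^{CN}.
$$

*Proof.* Let $F$ be bounded, Lipschitz and symmetric. Let $\langle\cdot\rangle$ denote the expectation in $u=e^{\lambda F}\psi/\|e^{\lambda F}\psi\|$. Agmon's identity [1] and differentiation give

$$
h(u)=E+\lambda^2\langle|\nabla F|^2\rangle,\qquad\partial_\lambda\log\|e^{\lambda F}\psi\|=\langle F\rangle.\tag{4.6}
$$

First take $F=\sum_j\min\{1,(D(x_j)/R-1)_+\}$, so that $\mathcal N_{2R}\le F\le\mathcal N_R$ and $|\nabla F|^2\le NR^{-2}$. For $0\le\lambda\le R^{1/20}$, Proposition 4.3 gives $\langle F\rangle\le CNR^{-1/20}$. Integrating in $\lambda$, we get

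$$
\int\exp\big(2R^{1/20}\mathcal N_{2R}\big)|\psi|^2\le e^{CN}.
$$

We have $W_2\le CN+C\sum_RR^{-1/60}\cdot R^{1/20}\mathcal N_{2R}$, where $R$ runs over the powers of two above $R_0$. By convexity, $\|e^{cW_2}\psi\|\le e^{CN}$.

Next take $F=\min\{W_1,T\}$ or $F=\min\{W,T\}$, with $T>0$. Combine (4.5), (4.6), (2.2) and the bound $h(u)\ge\frac12\|\nabla u\|^2-CN$. For $0\le\lambda\le c$, this gives

$$
\|\nabla u\|^2+\Big\langle\sum_j\delta_j^{-2}\Big\rangle\le CN,\tag{4.7}
$$

uniformly in $T$. For the first choice of $F$ it follows that $\langle F\rangle\le CN$, and so $\|e^{cW_1}\psi\|\le e^{CN}$. By the Cauchy–Schwarz inequality, $\|e^{sW}\psi\|\le e^{CN}$ for small $s$. Now apply (4.7) with the second choice of $F$ and $\lambda=s$, and let $T\to\infty$. ∎

## 5. Graded coverings of the configuration space

### 5.1. Cluster coordinates

We replace $\|\cdot\|_x$ by a norm whose balls are comparable to parallelepipeds. Let $x\notin S$ and $k\ge0$. A *$k$-cluster* is a connected component of the graph on $\{0,\dots,N\}$ whose edges are the pairs with $d_{ij}\le2^{-k}$. There is only one $0$-cluster. For $i\neq j$, let $\ell_{ij}=2^{-k}$, where $k$ is the largest integer such that $i$ and $j$ lie in the same $k$-cluster. Then $\ell_{ij}<2d_{ij}$, and $\ell_{ij}\ge\delta_j$ for $j\ge1$. Put

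$$
|w|_x=\max_{0\le i<j\le N}\frac{|w_i-w_j|}{\ell_{ij}},\qquad\mathcal B_x(r)=\{x'\in\mathbb R^{3N}:|x'-x|_x\le r\}.
$$

Thus $\|w\|_x\le2|w|_x$. For $j\ge1$, put $h_j=\min_{i<j}\ell_{ij}$, and let $j^-$ be the smallest index attaining this minimum. The *cluster coordinates* of $w$ are the components of the vectors $(w_j-w_{j^-})/h_j$. Let $[w]_x$ be the largest of their absolute values.

**Lemma 5.1.** *(i) If $|x'-x|_x\le\frac14$, then $\frac12\le d_{ij}(x')/d_{ij}(x)\le\frac32$. Moreover, the norms $|\cdot|_x$ and $|\cdot|_{x'}$ differ by at most a factor $2$, and $|W(x')-W(x)|\le2N$.*

*(ii) If $\pi$ is a permutation and $|\pi x-x|_x<\frac12$, then $\pi$ is the identity.*

*(iii) $[w]_x\le|w|_x\le7[w]_x$.*

*Proof.* (i) The first claim holds because $\|x'-x\|_x\le\frac12$, and the others follow from it.

(ii) Let $w=\pi x-x$, and let $m>0$ be the maximum of $|w_j|$ on a nontrivial cycle of $\pi$. For $i,j$ in this cycle we have $\ell_{ij}<2m$, and so $|w_i-w_j|<m$. But $w$ has mean zero on the cycle, so $|w_j|<m$ there, a contradiction.

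(iii) The first inequality is clear. The index $j^-$ is the smallest in the cluster of $j$ at scale $h_j$. Hence $h_{j^-}\ge2h_j$ if $j^-\ne0$. Starting at any element of a $k$-cluster and iterating $j\mapsto j^-$, we reach its smallest element by steps whose values $h_j$ sum to at most $2\cdot2^{-k}$. So $|w_i-w_j|\le4\sqrt3\,\ell_{ij}[w]_x$. ∎

### 5.2. Counting the cells

Fix a rational number $0<\kappa\le10^{-4}\theta$. The number of labeled trees on $N$ electrons grows faster than exponentially. Antisymmetry allows us to count unlabeled trees instead.

**Proposition 5.2.** *For $A\ge N$ there is a set $\mathcal G\subset\{W\le4A\}$, with $|\mathcal G|\le(CA/N)^{91N}$, such that the balls $\mathcal B_{\pi\nu}(\kappa)$ cover $\{W\le A\}$ as $\nu$ runs over $\mathcal G$ and $\pi$ over the permutations.*

*Proof.* Put $\gamma=\kappa/8$. Consider a plane forest whose $M$ roots are the nuclei and whose $N$ other vertices are labeled in depth-first order. There are at most $4^{N+M}$ such forests. Given integers $k_j\ge0$ and vectors $m_j\in\mathbb Z^3$, define a point $\nu$ recursively by

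$$
\nu_j=(\text{position of the parent of }j)+\gamma2^{-k_j}m_j.\tag{5.1}
$$

We call $\nu$ a *candidate* if $\sum_j(k_j+|m_j|^{1/30})\le C_3A$, where $C_3\ge1$ is chosen below. With $\tau=N/(C_3A)$, the number of admissible $(k_j,m_j)_j$ is at most

$$
e^N\Big(\sum_{k\ge0,\ m\in\mathbb Z^3}e^{-\tau(k+|m|^{1/30})}\Big)^N\le(C\tau^{-91})^N.
$$

Let $\mathcal G$ be any set of candidates that contains all those with $W\le3A$ and none with $W>4A$.

Let $W(x)\le A$. Take a minimal spanning tree of $\{0,\dots,N\}$ for the weights $d_{ij}$, rooted at $0$. Its edges of length at most $2^{-k}$ span the $k$-clusters. If $i$ is the parent of $j$, define $k_j$ by $\ell_{ij}=2^{-k_j}$. If $i=0$, attach $j$ to its nearest nucleus instead. For $\nu=x+w$, condition (5.1) says that $w_j-w_i$ lies in a prescribed coset of $\gamma2^{-k_j}\mathbb Z^3$.

We solve these conditions by downward induction on $k$, ignoring for the moment the normalization $w_0=0$. We claim that on each $k$-cluster there is a solution with $|w_j|\le2\gamma2^{-k}$. For large $k$ the clusters are single points, and we take $w=0$. In general, a $k$-cluster is a tree of $(k+1)$-clusters joined by edges with $k_j=k$. We translate the solutions on these subclusters one after another, each by a vector of length at most $\gamma2^{-k}$, to meet the new conditions. This proves the claim.

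Later translations do not change the differences within a cluster. After subtracting $w_0$, we thus have $|w|_x\le4\gamma$. By Lemma 5.1(i), $x\in\mathcal B_\nu(\kappa)$ and $W(\nu)\le3A$. Finally, $k_j\le\log_2(1/\delta_j)$ and $|m_j|\le C(1+D(x_j))$. So $\nu$ is a permutation of a candidate, for a suitable $C_3$. ∎

## 6. Approximation and computation of ground states

### 6.1. Exponential convergence, uniformly in the number of electrons

We use the partition of unity method of Melenk and Babuška [18]. Let $\mathcal G^*$ be the family of the points $\pi\nu$, indexed by the pairs $(\pi,\nu)$ with $\nu\in\mathcal G$. For $\mu\in\mathcal G^*$ put

$$
\varphi_\mu=\min\{1,(2-|x-\mu|_\mu/\kappa)_+\},\qquad\chi_\mu=\frac{\varphi_\mu}{\max\{1,\sum_{\mu'}\varphi_{\mu'}\}},\qquad\zeta=\min\{1,(A-W)_+\}.
$$

Then $\sum\chi_\mu=1$ on $\{W\le A\}$. For $\nu\in\mathcal G$, the parallelepiped $Q_\nu=\{x:[x-\nu]_\nu\le2\kappa\}$ has volume at most $1$, and

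$$
\operatorname{supp}\chi_\nu\subset Q_\nu\subset\mathcal B_\nu(14\kappa).
$$

Its $N!$ permuted copies are disjoint, by Lemma 5.1. So at most $|\mathcal G|\le e^{CA}$ of the $\chi_\mu$ are nonzero at any point. Since $\delta_j(\nu)\ge e^{-4A}$, we have $|\nabla\chi_\mu|\le e^{CA}$.

Let $p=(p_\nu)_{\nu\in\mathcal G}$ be $\mathbb C^{2^N}$-valued polynomials of degree at most $P$. Put $p_{\pi\nu}=\operatorname{sgn}(\pi)\,\pi p_\nu$, where $\pi$ acts on positions and spins, and

$$
v_p=\sum_{\mu\in\mathcal G^*}\chi_\mu p_\mu.
$$

The functions $\zeta v_p$ form a subspace $X(A,P)\subset\mathcal H^1$, which does not depend on the charges. We can now prove (1.3).

**Theorem 6.1.** *For $L\ge1$ there are $A,P\le C(L+N)$ such that $X_L=X(A,P)$ satisfies*

$$
\dim X_L\le C^N(1+L/N)^{94N},\qquad\operatorname{dist}_{H^1}(\psi,X_L)\le e^{-L}
$$

*for every normalized ground state $\psi$.*

*Proof.* Let $T_\mu$ be the Taylor polynomial of $\psi$ at $\mu$ of degree $P$. By Theorem 3.4, $|\psi(\mu+w)|\le e^{CA}(N!)^{-1/2}$ for complex $w$ with $|w|_\mu<\theta/2$. Cauchy's estimate on complex lines through $\mu$ bounds $\psi-T_\mu$ by $2^{-P}$ times this quantity for $|w|_\mu\le\theta/4$. A second application gives

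$$
|\partial^\beta(\psi-T_\mu)|\le e^{CA}2^{-P}(N!)^{-1/2}\quad\text{on }\mathcal B_\mu(\theta/8),\qquad|\beta|\le2.\tag{6.1}
$$

We have

$$
\psi-\zeta v_T=(1-\zeta)\psi+\zeta\sum_\mu\chi_\mu(\psi-T_\mu).
$$

By (4.5) and Theorem 4.4, the first term has $H^1$ norm at most $e^{CN-sA}$. The second is supported in a set of volume at most $N!\,|\mathcal G|$. The factorials cancel by (6.1), so its $H^1$ norm is at most $e^{CA}2^{-P}$.

Take $A$ to be a large multiple of $L+N$, and then $P$ a large multiple of $A$. The dimension is at most $|\mathcal G|\,2^N\binom{P+3N}{3N}\le(CA/N)^{94N}$. ∎

### 6.2. Computing the energy

Galerkin's method in $X_L$ would require integrals of the functions $\chi_\mu$. We avoid them with a least squares method that integrates only polynomials over parallelepipeds.

**Theorem 6.2.** *For fixed $Z_*$ and $d_*$, there is a deterministic algorithm with the following property. Given an integer $L\ge1$ and rational data of bit length $b$ satisfying (1.1), it computes $E$ with error at most $e^{-L}$ in at most $(2+L/N)^{CN}b^C$ bit operations.*

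*Proof.* Put $A=C_5(L+N)$, $B=C_4A$ and $P=2B$. We choose first the integer $C_4$ and then the integer $C_5$ large. In particular, we arrange that $P\le e^A$ and $|\mathcal G|\le e^{sA/4}$. In Steps 2 and 3, the constants $C$ do not depend on $C_4$ or $C_5$.

*Step 1: the discrete problem.* Call $\mu\in\mathcal G^*$ a *neighbor* of $\nu\in\mathcal G$, written $\mu\sim\nu$, if $[\mu-\nu]_\nu\le22\kappa$. Lemma 5.1 has the following consequences:

- If $\operatorname{supp}\chi_\mu$ meets $Q_\nu$, then $\mu\sim\nu$.
- If $\mu\sim\nu$, then $Q_\nu\subset\mathcal B_\mu(336\kappa)\subset\mathcal B_\mu(\theta/8)$.
- Each element of $\mathcal G$ has at most one permutation that is a neighbor of $\nu$.

Let $\partial\mathcal G\subset\mathcal G$ contain all the $\nu$ with $W(\nu)\ge A-3N$ and none with $W(\nu)<A-4N$. If $\nu\notin\partial\mathcal G$, then $\zeta=1$ on $Q_\nu$. Let $\omega_\nu=\sum_j\delta_j(\nu)^{-2}$, which is rational.

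The potential is holomorphic and bounded by $e^{CA}$ for $\|w\|_\nu<\theta$. Rounding its Taylor polynomial of degree $P$, we get a rational polynomial $V_\nu$ with $|V-V_\nu|\le e^{-B}$ on $Q_\nu$.

Write $\|\cdot\|_\nu$ for the norm of $L^2(Q_\nu)$. For real polynomials $p=(p_\nu)$ and real $\lambda$, put $\|p\|^2=\sum_\nu\|p_\nu\|_\nu^2$ and

$$
\mathcal Q_\lambda(p)=e^B\sum_{\nu\in\mathcal G}\Big(\|(-\Delta+V_\nu-\lambda)p_\nu\|_\nu^2+\sum_{\mu\sim\nu}\|p_\nu-p_\mu\|_\nu^2\Big)+e^{sA}\sum_{\nu\in\partial\mathcal G}\omega_\nu\|p_\nu\|_\nu^2.
$$

In the computation, $e^B$ and $e^{sA}$ are replaced by integers that exceed them by at most a factor two. The form $\mathcal Q_\lambda(p)-\|p\|^2$ is positive definite as $\lambda\to-\infty$. Let $\lambda_*$ be the least $\lambda$ at which it is not. This is the least real root of its determinant. We show that

$$
E-e^{-sA/2}\le\lambda_*\le E.\tag{6.2}
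$$

*Step 2: the upper bound.* Take a real ground state with $\|\psi\|^2=N!$, and let $p_\nu=T_\nu$. By Proposition 5.2 and Theorem 4.4, $\sum_\nu\|\psi\|_\nu^2\ge\frac12$. So $\|p\|^2\ge\frac14$ by (6.1). Also by (6.1), the first term of $\mathcal Q_E(p)$ is at most $e^{CA-B}$.

For $\nu\in\partial\mathcal G$, the permuted copies of $Q_\nu$ are disjoint and lie in $\{W\ge A-6N\}$. Theorem 4.4 gives $\omega_\nu\|\psi\|_\nu^2\le e^{CN-2sA}$. Hence the second term is at most $|\mathcal G|e^{CN-sA}+e^{CA-B}$. Thus $\mathcal Q_E(p)<\|p\|^2$, and $\lambda_*\le E$.

*Step 3: the lower bound.* Let $\mathcal Q_\lambda(p)\le\|p\|^2=1$ and $v=v_p$. Markov's inequality, applied in each cluster coordinate, gives $\|\nabla q\|_\nu\le e^{CA}\|q\|_\nu$ for polynomials $q$ of degree at most $P$. In particular, the smallness of the residuals forces $|\lambda|\le e^{CA}$.

On $Q_\nu\cap\{W<A\}$ we have $v-p_\nu=\sum_{\mu\sim\nu}\chi_\mu(p_\mu-p_\nu)$. With norms taken over this set, it follows that

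$$
\|v-p_\nu\|_{H^1}\le e^{CA-B/2},\qquad\|v\|_{H^1}\le e^{CA},\qquad\|(-\Delta+V-\lambda)p_\nu\|\le2e^{-B/2}.\tag{6.3}
$$

The cells of $\partial\mathcal G$ contribute at most $e^{-sA}$ to $\|p\|^2$. So some $\nu\notin\partial\mathcal G$ has $\|p_\nu\|_\nu^2\ge1/(2|\mathcal G|)$, and therefore

$$
\|\zeta v\|^2\ge N!\,\|v\|_\nu^2\ge N!/(4|\mathcal G|).\tag{6.4}
$$

Let $q_\lambda$ be the bilinear form of $-\Delta+V-\lambda$. By the IMS identity and symmetry,

$$
\frac{q_\lambda(\zeta v,\zeta v)}{N!}=\sum_{\nu\in\mathcal G}\Big(q_\lambda(\chi_\nu\zeta^2v,p_\nu)+q_\lambda(\chi_\nu\zeta^2v,v-p_\nu)+\int\chi_\nu|\nabla\zeta|^2|v|^2\Big).
$$

After an integration by parts in the first term, (6.3) bounds the first two terms by $e^{CA-B/2}$. The third vanishes unless $\nu\in\partial\mathcal G$. In that case (4.5) bounds it by $C\omega_\nu\|p_\nu\|_\nu^2+e^{CA-B}$. The whole sum is thus at most $Ce^{-sA}$. By (6.4) and the variational principle,

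$$
E-\lambda\le C|\mathcal G|e^{-sA}\le e^{-sA/2}.
$$

This proves (6.2).

*Step 4: the cost.* The candidates (5.1) can be listed directly. The sets $\mathcal G$ and $\partial\mathcal G$ require $W$ only up to an error $\frac13$.

To find the neighbors, we must decide for each $\nu,\nu'\in\mathcal G$ whether $\pi\nu'\sim\nu$ for some $\pi$. This asks for a bijection subject to one constraint on each edge $(j,j^-)$ of a tree. Dynamic programming solves it in $2^{O(N)}$ steps. One builds each subtree child by child and records the possible images of its root and of its vertex set.

The matrix of $\mathcal Q_\lambda(p)-\|p\|^2$ has size at most $(CA/N)^{94N}$. Its entries are quadratic in $\lambda$. Their coefficients are integrals over cubes, in cluster coordinates, of rational polynomials with at most $(CA/N)^{3N}$ monomials, and they are computed exactly. The determinant is found by interpolation and Gaussian elimination, and its least real root by Sturm's method. Each of these steps takes time polynomial in $(CA/N)^N$ and $b$. ∎

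### 6.3. Optimality

The next result shows that the bound of Theorem 6.1 has the right form.

**Theorem 6.3.** *For all $N\ge2$ and $L\ge1$ there are positions of $N$ nuclei with the following property. Suppose that a subspace $X\subset\mathcal H$ approximates in $L^2$, with error $e^{-L}$, some normalized ground state for each choice of charges satisfying (1.1). Then*

$$
\dim X\ge c\,(2+L/N)^{cN}.
$$

*Proof.* Let $e_l(Z)$ be the bottom of the spectrum of an atom of charge $Z$ with $l$ electrons, without symmetry conditions. Then $e_1(Z)=-Z^2/4$, with normalized eigenfunction $\phi_Z$ proportional to $e^{-Z|y|/2}$. The repulsion gives $e_2(1)>-\frac12$, and averaging over pairs gives $e_l\ge\frac l2e_2$ for $l\ge2$.

Assume $|Z_k-1|\le\eta$, and distribute the electrons among infinitely separated nuclei, allowing some to be free. If $j\ge1$ electrons are not alone at a nucleus, their energy is at least $j(-\frac14+c-C\eta)$. Placing them singly on the $j$ remaining nuclei gives at most $j(-\frac14+C\eta)$. For a small universal $\eta$, the unique optimum thus has one electron at each nucleus.

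By IMS localization, as the distances between the nuclei tend to infinity, each ground state approaches the normalized antisymmetrization of $\prod_k\phi_{Z_k}(x_k-a_k)$ times some unit spin vector.

Let $n=\lfloor N/2\rfloor$ and $m\ge2$. Give the $i$-th pair of nuclei the charges $1\pm\eta l_i/m$, with $1\le l_i\le m$, and give a leftover nucleus the charge $1$. This yields $m^n$ ground states. Let $\Gamma$ be the Gram matrix of the functions $\phi_{1+\eta l/m}$. Up to an error that we may make arbitrarily small, the Gram matrix of the ground states is the entrywise product of $\Gamma^{\otimes n}$ with a positive semidefinite matrix with unit diagonal. By Schur's theorem, the spectrum of this product lies in $[\lambda_{\min}(\Gamma)^n,\lambda_{\max}(\Gamma)^n]$.

For $m=2$ we have $\lambda_{\max}(\Gamma)<2$. Summing the squared norms of the projections of the $2^n$ states onto $X$ gives $\dim X\ge\frac12(2/\lambda_{\max}(\Gamma))^n$. This settles the case of bounded $L/N$.

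For general $m$, a combination of the $\phi_{1+\eta l/m}$ is $e^{-|y|/2}$ times a polynomial of degree $m$ in $z=e^{-\eta|y|/(2m)}$. For $m\le|y|\le2m$, the variable $z$ covers a fixed interval. On it, the $L^2$ norm of a polynomial is at least $e^{-Cm}$ times the norm of its coefficients. Hence $\lambda_{\min}(\Gamma)\ge e^{-Cm}$. If $L\ge C'mN$ with $C'$ large, the approximants in $X$ of the $m^n$ states are therefore linearly independent. So $\dim X\ge\lfloor L/(C'N)\rfloor^n$, which settles the case of large $L/N$. ∎

Theorem 3.4 holds for excited states as well, but our proof of Theorem 4.4 uses the minimality of $E$. We leave open the extension of Theorems 6.1 and 6.2 to excited states, and the best constant in the exponent of (1.3).

## References

[1] S. Agmon, *Lectures on exponential decay of solutions of second-order elliptic equations*, Princeton University Press, 1982.

[2] B. Ammann, C. Carvalho, V. Nistor, *Regularity for eigenfunctions of Schrödinger operators*, Lett. Math. Phys. 101 (2012).

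[3] B. Ammann, J. Mougel, V. Nistor, *A regularity result for the bound states of $N$-body Schrödinger operators: blow-ups and Lie manifolds*, arXiv:2012.13902.

[4] D. W. Berry, A. Tikku, S. Simon, R. Babbush, *Basis-set error bounds for first-quantised quantum simulation of chemistry*, arXiv:2610.35205.

[5] V. Ehrlacher, *Cut-off Jastrow factors and spectral Barron regularity of Coulombic electronic wave functions*, arXiv:2607.02492.

[6] S. Fournais, M. Hoffmann-Ostenhof, T. Hoffmann-Ostenhof, T. Ø. Sørensen, *Analyticity of the density of electronic wavefunctions*, arXiv:math-ph/0211075.

[7] S. Fournais, M. Hoffmann-Ostenhof, T. Hoffmann-Ostenhof, T. Ø. Sørensen, *Analytic structure of many-body Coulombic wave functions*, Comm. Math. Phys. 289 (2009).

[8] S. Fournais, T. Ø. Sørensen, *Estimates on derivatives of Coulombic wave functions and their electron densities*, arXiv:1803.03495.

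[9] M. Griebel, J. Hamaekers, *Sparse configuration interaction for the electronic Schrödinger equation revisited*, arXiv:2606.20385.

[10] W. Hunziker, *Distortion analyticity and molecular resonance curves*, Ann. Inst. H. Poincaré Phys. Théor. 45 (1986).

[11] T. Jecko, *A new proof of the analyticity of the electronic density of molecules*, arXiv:0904.0221.

[12] T. Kato, *On the eigenfunctions of many-particle systems in quantum mechanics*, Comm. Pure Appl. Math. 10 (1957).

[13] E. H. Lieb, *Variational principle for many-fermion systems*, Phys. Rev. Lett. 46 (1981).

[14] E. H. Lieb, W. Thirring, *Bound for the kinetic energy of fermions which proves the stability of matter*, Phys. Rev. Lett. 35 (1975).

[15] E. H. Lieb, H.-T. Yau, *The stability and instability of relativistic matter*, Comm. Math. Phys. 118 (1988), 177–213.

[16] Y. Maday, C. Marcati, *Weighted analyticity of Hartree–Fock eigenfunctions*, arXiv:2010.06923.

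[17] C. Marcati, J. Opschoor, P. Petersen, C. Schwab, *Exponential ReLU neural network approximation rates for point and edge singularities*, arXiv:2010.12217.

[18] J. M. Melenk, I. Babuška, *The partition of unity finite element method: basic theory and applications*, Comput. Methods Appl. Mech. Engrg. 139 (1996).

[19] P. Ming, H. Yu, *Sharp mixed spectral Barron regularity of Coulombic many-electron wave functions*, arXiv:2609.00872.

[20] L. Onsager, *Electrostatic interaction of molecules*, J. Phys. Chem. 43 (1939).

[21] OpenAI, *QMA-hardness of continuum Coulomb energy with unit nuclear charges*, preprint, github.com/openai/math, 2026.

[22] OpenAI, *Uniform excess charge for Coulomb molecules and the outer radius of neutral atoms*, preprint, github.com/openai/math, 2026.

[23] S. Scholz, H. Yserentant, *On the approximation of electronic wavefunctions by anisotropic Gauss and Gauss–Hermite functions*, arXiv:1612.00360.

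[24] E. M. Stein, *Singular integrals and differentiability properties of functions*, Princeton University Press, 1970.

[25] H. Yserentant, *Regularity and approximability of electronic wave functions*, Lecture Notes in Mathematics 2000, Springer, 2010.

[26] G. M. Zhislin, *Discussion of the spectrum of Schrödinger operators for systems of many particles*, Trudy Moskov. Mat. Obšč. 9 (1960).
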